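\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,a4wide}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\rt}{\mathsf{rt}}
\newcommand{\len}{\mathsf{len}}
\newcommand{\floor}[1]{\lfloor #1 \rfloor}
\newcommand{\ceil}[1]{\lceil #1 \rceil}

\begin{document}

\title[Routing on the hypercube]{The routing number of the hypercube is
  asymptotic to its dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
  Place a token on each vertex of the $n$-dimensional hypercube, and in one
  step exchange tokens along the edges of a matching. The \emph{routing
  number} is the least number of steps that suffices for every permutation of
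  the tokens. Alon, Chung and Graham raised the problem of finding its growth
  rate, and the known bounds, $n+1$ and $2n-2$, differ by a factor of two. In
  this article we prove that the routing number is $n+O(n/(\log n)^{1/4})$.
  The proof regards each step as a local involution of the state space of a
  Boolean system and runs different update orders on different invariant
  subcubes. We close with several questions that remain open.
\end{abstract}

\maketitle

A state of a system with $n$ binary coordinates is a vertex of the hypercube
$Q_n$, and an invertible update of one coordinate is an involution that
exchanges some pairs of adjacent vertices. Macauley, McCammond and
Mortveit~\cite{MMM} study asynchronous systems through the group that such
local involutions generate, which they analyze one orbit at a time. Here we
apply that point of view to a question about word length. We allow the updated
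coordinate to depend on the state, so that the generators are all the matchings
of $Q_n$. They generate the full symmetric group, and the diameter of this group
is the \emph{routing number} $\rt(Q_n)$.

Routing numbers were introduced by Alon, Chung and Graham~\cite{ACG}. They
observed that $n\le\rt(Q_n)\le 2n-1$, where the upper bound comes from the
recursion behind the Bene\v{s} network~\cite{Benes,BA}. They left the leading
constant as an open problem and suggested that it is nearer to $1$ than to $2$.
The best bounds known to us are those of Li, Lu and Yang~\cite{LLY}, who proved
$n+1\le\rt(Q_n)\le 2n-2$ for $n\ge3$. We show that the leading constant is $1$.

Our decomposition resembles that of~\cite{MMM}: the updates of a
set of coordinates act separately on each of their orbits, and the actions on
different orbits are combined in a direct product. We use this in two transverse
directions. A small set of coordinates serves to sort tokens, and each value of
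these coordinates carries its own sequence of updates of all the others. We also
use the idea of Valiant and Brebner~\cite{VB} of sending every token through a
random intermediate vertex. Their paths have length about $n$ on average, but
their model allows tokens to queue. In ours every vertex holds exactly one token
at all times, tokens move only by exchange, and even the unluckiest token must
arrive in time. Most of the work goes into these three requirements.

Section~\ref{sec:moves} contains definitions, the main theorem and standard
tools. Section~\ref{sec:lanes} shows how to repair a routing that fails for a
sparse set of tokens. Section~\ref{sec:random} moves almost all tokens along
independent random geodesics at nearly full speed, and Section~\ref{sec:middle}
joins two such motions and proves the theorem. Some open problems are collected
at the end.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
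\section{Local Involutions}\label{sec:moves}

We identify the vertices of $Q_n$ with $\F_2^n$. The Hamming weight of $x$ is
$|x|$, so the distance between $x$ and $y$ is $|x+y|$. Permutations are composed
from right to left.

\begin{defn}[Moves and length]
  A \emph{move} is a permutation $\tau$ of $Q_n$ with $\tau^2=1$ and
  $|\tau(x)+x|\le1$ for all $x$. The \emph{length} $\len(\pi)$ of a permutation
  is the least number of moves whose product is $\pi$, and $\rt(Q_n)$ is the
  largest length. Note that $\len(\pi^{-1})=\len(\pi)$.
\end{defn}

\begin{defn}[Tokens and schedules]
  We name each token by the vertex at which it starts. A \emph{placement} is a
  bijection from tokens to vertices. A \emph{schedule} of length $T$ is a
  sequence $g=(g_0,\dots,g_T)$ of placements in which $g_0$ is the identity and
  every $g_tg_{t-1}^{-1}$ is a move.
\end{defn}

\begin{thm}[Routing number]\label{thm:main}
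  There is a constant $c$ such that, for all $n\ge2$,
  \[
    n\le\rt(Q_n)\le n+\frac{c\,n}{(\log n)^{1/4}}.
  \]
\end{thm}

The lower bound holds because $Q_n$ has diameter $n$. For the upper bound we
repeatedly use K\"onig's theorem: a bipartite multigraph of maximum degree at
most $k$ has a proper edge coloring with $k$ colors. We also use the following
observation without further comment.

\begin{rem}[Orbits in parallel]
  Suppose that a permutation preserves every part of a partition of $Q_n$ into
  subcubes. Moves on disjoint subcubes combine into a single move, so its length
  is at most the largest length of its restrictions to the parts.
\end{rem}

The next two statements are classical~\cite{Benes,BA}; see also~\cite{BGT}. We
include the proofs since we need the form of the middle factor.

\begin{prop}[Three factors]\label{prop:three}
  Let $U$ and $V$ be finite sets. Every permutation $\pi$ of $U\times V$ can be
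  written $\pi=b\pi'a$, where $a$ and $b$ change only the $U$-coordinate and
  $\pi'$ changes only the $V$-coordinate.
\end{prop}

\begin{proof}
  Form a bipartite multigraph on two copies of $V$, with an edge from $z_V$ to
  $\pi(z)_V$ for each $z\in U\times V$. It is $|U|$-regular, so it has a proper
  edge coloring $z\mapsto\chi(z)\in U$. Let $a$, $\pi'$ and $b$ be the three
  bijections
  \[
    z\mapsto(\chi(z),z_V)\mapsto(\chi(z),\pi(z)_V)\mapsto\pi(z).\qedhere
  \]
\end{proof}

\begin{cor}[Bene\v{s} bound]\label{cor:benes}
  For every $k$ we have $\rt(Q_k)\le2k$.
\end{cor}

\begin{proof}
  Take $U$ to be one coordinate. Then $a$ and $b$ are moves and $\pi'$ preserves
  two copies of $Q_{k-1}$, so induction applies.
\end{proof}

\begin{rem}[One coordinate at a time]
  At most $n2^{2^{n-1}}$ moves involve only one coordinate. Comparing this with
  $(2^n)!$ shows that some permutations need $2n-O(1)$ moves of that kind. Any
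  proof of Theorem~\ref{thm:main} must therefore update different coordinates in
  different places.
\end{rem}

\begin{rem}[Tail bounds]
  Let $S$ be a sum of independent indicator variables, or a Poisson variable,
  and let $0<\delta\le1$. Chernoff's bounds~\cite[Chapter~2]{JLR} state that
  $\Pr[S\ge(1+\delta)M]\le\exp(-\delta^2M/3)$ if the mean is at most $M$, and
  that $\Pr[S\le(1-\delta)M]\le\exp(-\delta^2M/3)$ if the mean equals $M$.
  Hoeffding's bound~\cite{Hoeffding} states that a sum of $k$ independent
  variables with values in $[0,H]$ exceeds its mean by $tH$ or more with
  probability at most $\exp(-2t^2/k)$, and likewise for the lower tail.
\end{rem}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Stations and Lanes}\label{sec:lanes}

From now on $n$ is assumed to be sufficiently large, and all implied constants
are absolute. Let $B$ be the largest power of $2$ that is at most
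$(\log_2n)^{1/4}$. The other parameters are listed in Table~\ref{tbl:parameters}.
They satisfy
\begin{equation}\label{eq:parameters}
  d/2\le T\le d/2+\theta,\qquad 2m\le\theta,
\end{equation}
and both $\mu^{-1}$ and $\exp(-\theta^2/d)$ are at most $\exp(-n^{0.9})$.

\begin{table}[ht]
\begin{tabular}{|l|l|}\hline
  parameter & role \\ \hline\hline
  $s=\floor{n/B^3}$, \ $d=n-2s$ & dimensions of the factors of $Q_n$ \\ \hline
  $\mu=2^s$, \ $\lambda=\mu^2$ & numbers of bundles and of lanes \\ \hline
  $\beta=1/(2B)$ & density of the flips made in one stage \\ \hline
  $m=\floor{\beta d+d/B^2}$, \ $T=Bm$ & length of one stage and of $B$ stages \\ \hline
  $\theta=2d/B$ & unit of tolerated delay \\ \hline
  $r=n/B^4$ & tolerated error in one stage \\ \hline
  $q=\exp(-\sqrt n)$ & tolerated probability of failure \\ \hline
\end{tabular}\vspace*{3mm}
\caption{The parameters.\label{tbl:parameters}}
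\end{table}

\begin{defn}[Stations, lanes and bundles]
  Write $Q_n=Y\times Z\times Z'$ with $Y=\F_2^d$ and $Z=Z'=\F_2^s$. A
  \emph{station} is a set $\{y\}\times Z\times Z'$, which we identify with the
  vertex $y$ of $Y$. A \emph{lane} is a set $Y\times\{z\}\times\{z'\}$, and a
  \emph{bundle} is a set $Y\times Z\times\{z'\}$. Thus each bundle consists of
  $\mu$ lanes, and each station meets each of the $\lambda$ lanes once.
\end{defn}

The stations are the orbits of the group generated by the updates of the last
$2s$ coordinates. By Corollary~\ref{cor:benes}, this group is the direct product
of the symmetric groups on the stations, and its elements are short.

\begin{defn}[Sorts]
  A \emph{sort} is a permutation that preserves every station. It has length at
  most $4s$, and at most $2s$ if it also preserves every bundle.
\end{defn}

\begin{defn}[Congestion]
  The \emph{congestion} of an indexed family of walks in $Y$, or of subsets of
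  $Y$, is the largest number of members that contain a common station.
\end{defn}

Suppose that some tokens are given walks of length at most $\ell$, starting at
their current stations, and that these walks have congestion at most $C$. We can
color the walks greedily with $(\ell+1)C$ colors so that walks of the same color
are disjoint. If a sort puts each token in a lane reserved for its color, then
all of them can follow their walks simultaneously, by exchanging places with
whichever tokens they meet. The difficulty is that those other tokens are
displaced. The next two lemmas show how to put them back.

Call a permutation $\sigma$ of $Y$ \emph{short} if $|\sigma(y)+y|\le1$ for all
$y$. It need not be a move, since it may have long cycles. We first pair $\sigma$
with its inverse, a device familiar from block representations of cellular
automata~\cite{Kari,AN}, and then remove the inverse by a telescoping product in
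the manner of the Eilenberg swindle.

\begin{lem}[Inverse pairs]\label{lem:pair}
  If $\sigma$ is short, then the permutation that acts as $\sigma$ on one lane
  and as $\sigma^{-1}$ on another is a product of a sort, a move and a sort, all
  supported on these two lanes.
\end{lem}

\begin{proof}
  For each $y$ that $\sigma$ does not fix, take an edge from $y$ to $\sigma(y)$.
  Assign to it the token of the first lane at $y$ and the token of the second
  lane at $\sigma(y)$. These two tokens must exchange stations. The edges form a
  multigraph of maximum degree at most $2$, which is bipartite because $Y$ is.
  Color its edges properly with the two lanes, sort each token into the lane of
  its edge, and make all the exchanges in one move. A second sort returns every
  token to its original lane.
\end{proof}

\begin{lem}[Short permutations]\label{lem:short}
  If $\sigma$ is short, then the permutation that acts as $\sigma$ on one lane
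  and as the identity on $2d$ further lanes is a product of four sorts and four
  moves, all supported on these lanes and occurring in an order that does not
  depend on $\sigma$.
\end{lem}

\begin{proof}
  Let $\sigma_0=\sigma$. For $i=1,\dots,d$, apply Proposition~\ref{prop:three}
  with $U$ equal to the $i^{\rm th}$ coordinate to write
  $\sigma_{i-1}=b_i\sigma_ia_i$. Here $a_i$ and $b_i$ are moves. By the proof of
  that proposition, the vectors $\sigma_i(y)+y$ are obtained from the vectors
  $\sigma_{i-1}(y)+y$ by setting their $i^{\rm th}$ coordinate to $0$. Hence every
  $\sigma_i$ is short and $\sigma_d=1$.

  Call the given lane $0^+$ and the others $1^-,1^+,\dots,d^-,d^+$. First apply
  $(\sigma_i,\sigma_i^{-1})$ to the lanes $(i^-,i^+)$, for all $i\ge1$ in parallel,
  using Lemma~\ref{lem:pair}. Then apply
  \[
    (\sigma_{i-1},\sigma_i^{-1})=(b_i,1)(\sigma_i,\sigma_i^{-1})(a_i,1)
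  \]
  to the lanes $((i-1)^+,i^-)$, again in parallel. Lane $0^+$ receives $\sigma$,
  lane $d^+$ receives $\sigma_d^{-1}=1$, and every other lane receives a
  permutation followed by its inverse.
\end{proof}

\begin{prop}[Sparse corrections]\label{prop:sparse}
  Let $F$ and $G$ be placements and let $\ell\le n$. Suppose that every token
  whose stations in $F$ and $G$ differ has a walk between them of length at most
  $\ell$, and that these walks have congestion at most $\lambda/n^3$. Then
  $\len(GF^{-1})\le\ell+O(s)$.
\end{prop}

\begin{proof}
  Shorten the walks to paths and color them as above with
  $k=(n+1)\floor{\lambda/n^3}$ colors. Starting from $F$, use one sort and at most
  $\ell$ moves to take these tokens to their stations in $G$. Every other token
  began at its correct station, and has either stayed there or been pushed back
  one step along a path. So each station now holds at most $k$ misplaced tokens,
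  and each of them is adjacent to its correct station.

  Every station holds $\lambda$ tokens in every placement, so the number of
  misplaced tokens at $y$ equals the number of misplaced tokens bound for $y$.
  Add correctly placed tokens at $y$ to bring this number up to $k$. The bipartite
  multigraph that joins the current and correct stations of the chosen tokens is
  $k$-regular, so it splits into $k$ short permutations. Sort the tokens of each
  permutation into one lane. Since $(2d+1)k\le\lambda$, we can apply
  Lemma~\ref{lem:short} to all $k$ of them in parallel. A final sort produces $G$.
\end{proof}

Proposition~\ref{prop:sparse} can be afforded only when $\ell=o(n)$. Tokens with
far to go must travel while the main schedule is running. We make room for them
by suspending a few bundles at a time, so that the delay is shared among many
tokens.

\begin{defn}[Plans]\label{def:plan}
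  Let $g$ be a schedule of length $T$ that preserves every bundle. We call
  $g_t(p)$ the \emph{seat} of token $p$ at time $t$, and write $y_t(p)$ for its
  station. A \emph{plan} consists of such a schedule, a \emph{target} station for
  each token, and a division of the tokens into two kinds.
  \begin{itemize}
  \item A \emph{rider} $p$ has target $y_T(p)$.
  \item A \emph{walker} $p$ has a departure time $t_p\in\{0,m,\dots,Bm\}$ and a
    walk $W_p$ from $y_{t_p}(p)$ to its target, of length at most $T-t_p+6\theta$.
  \end{itemize}
  The \emph{footprint} of a walker consists of the stations on $W_p$ and the
  stations $y_t(p)$ with $t_p\le t\le T$. The congestion of the plan is the
  congestion of the footprints. The targets need not be evenly distributed.
\end{defn}

\begin{prop}[Executing a plan]\label{prop:execute}
  Suppose that a plan has congestion at most $C$, where $C$ is an integer with
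  $\mu\le C\le\lambda/n^{2B}$. Then there is a placement $F$ with
  $\len(F)\le T+4Bs$ in which every token not at its target has a walk to its
  target of length at most $7\theta$, and these walks have congestion at most
  $n^{2B}C$.
\end{prop}

\begin{proof}
  We proceed in $B$ stages, each made of one sort and $m$ moves. After $j$ stages
  every token is either \emph{attached} or \emph{detached}, and the following
  statements hold with $C_j=n^{2j}C$.
  \begin{enumerate}
  \item Every attached token $p$ is at $g_{jm}(p)$. Every walker with $t_p\le jm$
    is detached.
  \item Every detached token has a current walk from its station to its target,
    of length at most $T-jm+7\theta$.
  \item The traces of the tokens have congestion at most $C_j$.
  \end{enumerate}
  Here the \emph{trace} of a detached token $p$ consists of its current walk and
  the stations $y_t(p)$ with $t\ge jm$. The trace of an attached walker is its
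  footprint, and that of an attached rider is empty. For $j=0$ we detach the
  walkers with $t_p=0$. For $j=B$ the three statements give the proposition.

  Suppose that they hold for some $j<B$. Color the first $m$ steps of the current
  walks with $(m+1)C_j$ colors. \emph{Close} $\ceil{(m+1)C_j/\mu}$ bundles for this
  stage, and reserve one of their lanes for each color. This is possible because
  $(m+1)C_j\le\lambda$, and the number $k$ of closed lanes is at most $(m+2)C_j$.
  Let $N$ be the set of attached tokens in closed bundles.

  Choose a sort that puts each detached token in the lane of its color and fixes
  the attached tokens in open bundles. The tokens of $N$ fill the remaining
  vertices of their stations. Each of them is then either in a closed lane or in
  the seat of a detached token. Now make $m$ moves. In the open bundles we follow
  $g$. In the closed lanes the detached tokens advance along their walks, stopping
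  if they finish. This preserves (2) for them.

  Next we detach every $p\in N$. Its walk first retraces the at most $m$ steps
  through which it has just been carried. It then follows the stations $y_t(p)$
  from $t=jm$, until $t=T$ if $p$ is a rider, or until $t=t_p$ and onward along
  $W_p$ if $p$ is a walker. By \eqref{eq:parameters} its length is at most
  \[
    m+T-jm+6\theta\le T-(j+1)m+7\theta.
  \]
  We also detach the remaining walkers with $t_p=(j+1)m$, giving them the walks
  $W_p$. Thus (1) and (2) hold for $j+1$.

  Only the traces of the tokens in $N$ have grown. The retraced steps in closed
  lanes have congestion at most $(m+1)k$. Those made in the seats of detached
  tokens lie in the old traces of those tokens, so they have congestion at most
  $C_j$. The sets $\{y_t(p):t\ge jm\}$ with $p\in N$ have congestion at most
  $(T+1)k$, because these seats stay in the closed bundles under $g$. The new
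  congestion is therefore at most $2C_j+(T+m+2)(m+2)C_j\le n^2C_j$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Random Requests}\label{sec:random}

In this section we construct the main schedule. We begin with one lane in which
every token asks to flip a random set of coordinates. A short block of coordinates
can be translated by different vectors on different orbits. A single move, which
has many directions to choose from, suffices to put almost every token on an orbit
that performs the translation it wants.

\begin{lem}[Approximate routing]\label{lem:approx}
  There is a random pair $(v,f)$, consisting of a family $v=(v_y)_{y\in Y}$ of
  vectors in $Y$ and a permutation $f$ of $Y$, with the following properties.
  \begin{enumerate}
  \item All coordinates of all the $v_y$ are independent, and each equals $1$ with
    probability $\beta$.
  \item $\len(f)\le\beta d+d/(2B^2)+d/B^3$.
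  \item The law of $(v,f)$ is invariant under the translations of $Y$.
  \item The error $\varepsilon_y=f(y)+y+v_y$ satisfies
    $\Pr[|\varepsilon_y|>r]\le\exp(-n^{2/3})$.
  \end{enumerate}
\end{lem}

\begin{proof}
  It is enough to obtain (1), (2) and (4) for every $y$. Conjugating the whole
  construction by a uniformly random translation then gives (3) as well.

  Let $w=\ceil{B^{7/2}}$, $K=(2B)^w$ and $M=\floor{\sqrt n}$. Then $K$ is a power
  of $2$ and $K=n^{o(1)}$. Let $\Lambda$ be a vector space over $\F_2$ with $K$
  elements. Since $\beta=1/(2B)$, there is a map $\nu\colon\Lambda\to\F_2^w$ that
  sends a uniform element to a vector of $w$ independent bits of mean $\beta$.
  Set aside $K^2M$ \emph{control} coordinates of $Y$. Divide the others into
  $J\le d/w$ blocks of size $w$, with fewer than $w$ left over. Choose a linear
  map $h\colon Y\to\Lambda$ that depends only on the control coordinates and takes
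  each value, including $0$, on exactly $KM$ of the control unit vectors.

  Give every token an independent uniform \emph{label} in $\Lambda$ for each
  block, and let its vector $v_y$ be given on that block by $\nu$ of the label.
  Choose the other coordinates of $v_y$ independently. We treat the blocks in $J$
  rounds, and the labels of a block are not examined before its round.

  Consider one round, and condition on all previous ones. Let $u(y)$ be the label
  of the token now at $y$. These labels are independent and uniform. Let $\Gamma$
  be the graph of those edges $\{y,y'\}$ in control directions for which
  $h(y')=u(y)$ and $h(y)=u(y')$. Given $u(y)$, exactly $KM$ edges at $y$ satisfy
  the first condition, and they satisfy the second independently with probability
  $1/K$. So the degree of $y$ is binomial with mean $M$, and it lies within
  $M^{2/3}$ of $M$ except with probability $2\exp(-M^{1/3}/3)$.

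  Put $\Delta=\floor{M+M^{2/3}}$. Delete from $\Gamma$ the edges at vertices of
  degree greater than $\Delta$, color the rest properly with $\Delta$ colors, and
  make the move given by a uniformly random color class. If $y$ and all its
  neighbors in $Y$ have degree within $M^{2/3}$ of $M$, then $y$ is matched with
  probability at least $1-2M^{-1/3}$. Hence any given token is unmatched with
  probability at most $3M^{-1/3}$. A matched token lands at a vertex where $h$
  equals its label.

  Let $t=\floor{(1+1/B)\beta w}$. To finish the round, add $\nu(h(y))$ to the
  current block of every vertex $y$ with $|\nu(h(y))|\le t$. This takes $t$ moves,
  since $h$ is constant on each subcube spanned by the block. The total number of
  moves is at most $J(t+1)$, which proves (2).

  Say that a token \emph{misses} a round if it is unmatched or if its label $u$
  has $|\nu(u)|>t$. Given the previous rounds, this has probability at most
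  \[
    3M^{-1/3}+\exp\bigl(-\beta w/(3B^2)\bigr)
    \le 3M^{-1/3}+\exp(-\sqrt B/6)\le B^{-5}.
  \]
  The number of misses of a token is thus dominated by a binomial variable with
  mean at most $n/(wB^5)$. It is at most $2n/(wB^5)$ except with probability
  $\exp(-n/(3wB^5))\le\exp(-n^{2/3})$. The error vanishes on every block whose
  round was not missed, so in this case it has weight at most
  $K^2M+w+2n/B^5\le r$.
\end{proof}

The errors are small enough that a bundle has room for a share of lanes for each
possible error. This lets us correct them exactly for almost all tokens, and then
repeat the process $B$ times.

\begin{defn}[Clocks and guides]
  A \emph{clock} is a vector $U\in[0,1]^d$. Suppose that a token $p$ starts at
  station $x$ and has clock $U$. Its \emph{guide} is the path from $x$ that flips
  the coordinates $i$ with $U_i\le1/2$, in increasing order of $U_i$. (Ties have
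  probability zero below and are ignored.) For $0\le j\le B$, the
  \emph{checkpoint} $\gamma_j(p)$ is the vertex of the guide obtained by flipping
  the coordinates with $U_i\le j\beta$. The last checkpoint is the end of the guide.
\end{defn}

\begin{defn}[Ordinary tokens]
  Given a schedule of length $T$, a token $p$ is \emph{ordinary} if
  $y_{jm}(p)=\gamma_j(p)$ for all $j$ and the length of its guide is within
  $\theta$ of $d/2$.
\end{defn}

\begin{prop}[Following the guides]\label{prop:guides}
  On a single bundle $Y\times Z$ there is a random family of clocks, together with
  a random schedule of length $T$, such that
  \begin{enumerate}
  \item the clocks of the tokens are independent and uniform;
  \item the joint law is invariant under all automorphisms of the cube $Y$; and
  \item each token is ordinary with probability at least $1-q$.
  \end{enumerate}
\end{prop}

\begin{proof}
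  It is enough to obtain (1) with an expected fraction of at most $q$ tokens that
  are not ordinary. We can then apply a uniformly random automorphism of $Y$ and a
  uniformly random translation of $Z$ to the whole construction.

  \emph{Requests.} Number the tokens at each station $x$ from $1$ to $\mu$, and
  continue the list with fictitious tokens. Give them all independent uniform
  clocks. Let $\mu_0=\mu-\mu^{2/3}$, choose independent Poisson variables $N_x$ of
  mean $\mu_0$, and call the first $N_x$ tokens at $x$ \emph{active}.

  Fix $j$ with $1\le j\le B$. The \emph{request} of $p$ is
  $\gamma_j(p)+\gamma_{j-1}(p)$. Its law $P$ is that of $d$ independent bits of
  mean $\beta$. Consider the number of active tokens with $\gamma_{j-1}(p)=y$ and
  request $v$. By Poisson splitting, these numbers are independent Poisson
  variables as $(y,v)$ varies. Summing over the starting station shows that their
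  means are $\mu_0P(v)$.

  List the active tokens with $\gamma_{j-1}(p)=y$ in uniformly random order. It
  follows that the lengths of these lists are independent Poisson variables of
  mean $\mu_0$, and that, given the lengths, all the listed requests are
  independent with law $P$. Assign the $k^{\rm th}$ token of the list, and its
  request, to the vertex of the $k^{\rm th}$ lane at $y$, for $k\le\mu$. Give the
  unassigned vertices fresh requests with law $P$. Now all vertices of the bundle
  carry independent requests with law $P$.

  \emph{One stage.} In each lane, independently given the requests, choose $f$
  from its conditional law in Lemma~\ref{lem:approx} and apply it. Let $E$ be the
  set of vectors of weight at most $r$, so that
  \[
    |E|\le2^{O(n\log B/B^4)}\le\mu^{1/4}.
  \]
  For $\varepsilon\in E$ let $\omega(\varepsilon)$ be the probability that the error
  of a given token is $\varepsilon$. By translation invariance, this is also the
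  probability that the token arriving at a given vertex has error $\varepsilon$.
  Reserve $\floor{\mu\omega(\varepsilon)}$ lanes for $\varepsilon$. Sort as many
  tokens with error $\varepsilon$ as possible into these lanes, and translate the
  lanes by $\varepsilon$. This takes at most $2s+r$ moves.

  The number of tokens with error $\varepsilon$ at a station is binomial with
  parameters $\mu$ and $\omega(\varepsilon)$. It exceeds the number of reserved
  lanes by at most $\sqrt\mu+1$ in expectation. Call a vertex \emph{successful} if
  the moves just described change the station of its occupant by exactly its
  request. The expected fraction of unsuccessful vertices is at most
  $\exp(-n^{2/3})+2\mu^{-1/4}$.

  \emph{The schedule.} Let $\Omega$ be the event that every $N_x$ and every list
  length, for every $j$, is at most $\mu$. It fails with probability at most
  $(B+1)2^d\exp(-\mu^{1/3}/3)$, and in that case we make no moves. On $\Omega$, we
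  begin stage $j$ with a sort that puts every active token that is at its
  checkpoint $\gamma_{j-1}(p)$ on its assigned vertex. We then make the moves
  described above. The stage takes at most
  \[
    \beta d+d/(2B^2)+d/B^3+4s+r\le m
  \]
  moves, and we pad it to length $m$.

  On $\Omega$, an active token meets all its checkpoints if its $B$ assigned
  vertices are successful. The expected fraction of inactive tokens is at most
  $2\mu^{-1/3}$. The length of a guide differs from $d/2$ by more than $\theta$
  with probability at most $2\exp(-2\theta^2/d)$. The sum of all these failure
  terms over the $B$ stages is less than $q$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Meeting in the Middle}\label{sec:middle}

We now run Proposition~\ref{prop:guides} forward from the sources and backward
from the destinations, with guides that end at a common random station.
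Occasionally this station is too far from the destination. We cannot simply
remove such a token at the start, because such tokens may fill all the seats in
some region later on. Instead it keeps its seat until it has run out of slack.
The following lemma shows that tokens in this condition are rare at every station,
whatever the permutation may be.

Put $R=\floor{d/2+\theta}$. We use the standard estimate
$\binom dk\ge2^d\exp(-4(k-d/2)^2/d)/(d+1)$, which gives
\begin{equation}\label{eq:binomial}
  \binom dR\ge\frac{2^d\exp(-4\theta^2/d)}{d+1}.
\end{equation}

\begin{defn}[Far stations]
  Let $\sigma$ be a permutation of $Y$. A station $z$ is \emph{far for $x$} if
  $|x+z|\le R$ and $|x+z|+|z+\sigma(x)|\ge d+3\theta$.
\end{defn}

\begin{lem}[Far stations are rarely visited]\label{lem:far}
  For every permutation $\sigma$ of $Y$ and every $z\in Y$,
  \[
    \sum_{x\,:\,z\text{ is far for }x}\binom d{|x+z|}^{-1}
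    \le(d+1)^2\exp(-4\theta^2/d).
  \]
\end{lem}

\begin{proof}
  Consider the terms with $|x+z|=\rho$, where $\rho\le R$. For each of them,
  $\sigma(x)$ lies within distance $\rho-3\theta$ of the antipode of $z$. Since
  $\sigma$ is injective, these terms add up to at most
  \[
    \sum_{k\ge3\theta}\binom d{\rho-k}\Big/\binom d\rho
    \ \le\ \sum_{k\ge3\theta}\binom d{R-k}\Big/\binom dR,
  \]
  where the inequality follows from log-concavity. By Hoeffding's bound, the sum
  of the numerators on the right is at most $2^d\exp(-8\theta^2/d)$. Apply
  \eqref{eq:binomial} and sum over $\rho$.
\end{proof}

\begin{prop}[Two plans]\label{prop:plans}
  Let $\pi$ be a permutation of $Q_n$ that preserves every lane. There are two
  plans of congestion at most $6nq\lambda$ such that, for every $p$, the target of
  $p$ in the first plan equals the target of $\pi(p)$ in the second.
\end{prop}

\begin{proof}
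  Fix a token $p$, put $p'=\pi(p)$, and let $x$ and $x'$ be their stations. Let $A$
  be the set of coordinates where $x$ and $x'$ agree, and $D$ the set where they
  differ. Give $p$ a uniform clock $U$ in the first plan. Give $p'$ the clock $U'$
  in the second plan, where $U'_i=U_i$ for $i\in A$ and $U'_i=1-U_i$ for $i\in D$.
  The two guides end at the same station. Let $L$ and $L'$ be their lengths.

  Do this independently for all $p$. In each plan the clocks are then independent
  and uniform. In each bundle of each plan, choose the schedule from its
  conditional law in Proposition~\ref{prop:guides}, given the clocks. Different
  bundles are treated independently.

  \smallskip
  \emph{Targets and walks.} Every token that is not ordinary will be a walker with
  departure time $0$. There are three cases.

  \emph{Case I: $L$ and $L'$ are both at most $d/2+6\theta$.} The target is the
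  common end of the guides. Each of $p$ and $p'$ rides if it is ordinary, and
  otherwise walks along its guide. This case has probability at least $1/2$.

  \emph{Case II: $|L-d/2|\le\theta$ and $L'>d/2+6\theta$, or the same with $L$ and
  $L'$ exchanged.} We describe the first alternative, in which $p'$ is not
  ordinary. The other is symmetric. If a station $z$ differs from $x$ in $a$
  coordinates of $A$, then
  \[
    S(z):=|x+z|+|z+x'|=|D|+2a.
  \]
  Thus $S$ is nondecreasing along the guide of $p$, and its final value is
  $L+L'>d+5\theta$. Put $a^*=\ceil{|A|/2+2\theta}$, and let $y^*$ be the first
  station of the guide with $a=a^*$. Then $d+4\theta\le S(y^*)<d+4\theta+2$.

  The \emph{detour} of $p$ starts at $y^*$ and flips further coordinates of $D$, in
  uniformly random order, until its distance from $x$ is $R$. This is possible
  because $|x+y^*|\le L\le R$ and $R-a^*\le|D|/2$. Its last station $c^*$ is the
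  target. Since $S$ is constant on the detour,
  \begin{equation}\label{eq:closing}
    d/2+3\theta\le|c^*+x'|\le d/2+3\theta+3.
  \end{equation}
  The token $p'$ walks along the \emph{closing path}, which goes from $x'$ to $c^*$
  by flipping the necessary coordinates in increasing order of index.

  If $p$ is not ordinary, it walks along its guide to $y^*$ and then along the
  detour, for $R$ steps in all. If $p$ is ordinary, let $\gamma_j(p)$ be its first
  checkpoint at or beyond $y^*$. It departs at time $jm$, walks back along the guide
  to $y^*$, and takes the detour. Consecutive checkpoints of an ordinary token are
  at distance at most $m$, so $|x+y^*|\ge L-(B-j+1)m$. The walk therefore has length
  at most
  \[
    m+R-L+(B-j+1)m\le T-jm+3\theta.
  \]

  \emph{Case III: all other outcomes.} Now neither token is ordinary, so this case
  has probability at most $q$. Draw a fresh pair of clocks, coupled as before and
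  conditioned to satisfy Case~I. Both tokens walk along these \emph{substitute
  guides}, whose common end is the target.

  By \eqref{eq:parameters} and \eqref{eq:closing}, all the walks have the lengths
  required by Definition~\ref{def:plan}.

  \smallskip
  \emph{Expected congestion.} Fix a station $z$ and a lane, and let $\sigma$ be the
  permutation that $\pi$ induces on this lane. We bound the expected number of
  tokens starting in the lane whose footprints contain $z$. The construction is
  symmetric, so the bounds apply to both plans, with $\sigma^{-1}$ in place of
  $\sigma$ for the second. Footprints are made of four kinds of pieces.

  (a) \emph{The guide and the seats of a token that is not ordinary.} These visit at
  most $d+T+2$ stations. By translation invariance, their contribution is at most
  $q(d+T+2)\le2nq$.

  (b) \emph{Substitute guides.} Given Case~III, the law of a substitute clock is at
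  most twice the uniform law. The contribution is at most $2q(d+1)\le2nq$.

  (c) \emph{Detours, and the rest of the footprint of an ordinary token in Case~II.}
  We claim that all these stations are far for $x$. For the detour and the guide
  beyond $y^*$ this is immediate. A seat at or after the departure time is within
  distance $T$ of $x$, hence within distance $R$. It is also within distance $m$ of
  a checkpoint at or beyond $y^*$, so it has $S\ge d+4\theta-2m\ge d+3\theta$. This
  proves the claim.

  Put $\rho=|x+z|$. By invariance under the automorphisms of $Y$ that fix $x$, the
  guide visits $z$ with probability at most $\binom d\rho^{-1}$, and the same bound
  holds for the seat at any one time. We next show that
  \begin{equation}\label{eq:detour}
    \Pr[\text{$p$ has a detour and it visits $z$}]\le(d+1)\binom d\rho^{-1}.
  \end{equation}
  We may assume that $z$ differs from $x$ in $a^*$ coordinates of $A$ and in
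  $b\le|D|/2$ coordinates of $D$, so that $\rho=a^*+b$. Let $b^*$ be the number of
  coordinates of $D$ in which $y^*$ differs from $x$. The clock orders the
  coordinates uniformly, so the probability that there is a detour with $b^*=k$ is
  at most
  \[
    H(k)=\binom{|A|}{a^*}\binom{|D|}{k}\Big/\binom d{a^*+k}.
  \]
  The inequality $H(k+1)\ge H(k)$ is equivalent to
  $(|D|-k)a^*\ge(k+1)(|A|-a^*)$, which holds for $k<b$ because $a^*\ge|A|/2$. Hence
  there is a detour with $b^*\le b$ with probability at most $(d+1)H(b)$. The law of
  the detour is invariant under permutations of $A$ and of $D$, and a detour visits
  at most one of the $\binom{|A|}{a^*}\binom{|D|}{b}$ images of $z$ under these
  permutations. Dividing by this number proves \eqref{eq:detour}. By
  Lemma~\ref{lem:far}, the total contribution of the pieces in (c) is at most
  \[
    (T+d+3)(d+1)^2\exp(-4\theta^2/d)\le q/2.
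  \]

  (d) \emph{Closing paths.} By \eqref{eq:binomial} and \eqref{eq:detour}, a detour
  ends at any prescribed station with probability at most
  $(d+1)^22^{-d}\exp(4\theta^2/d)$. By \eqref{eq:closing} and Hoeffding's bound, the
  vector $c^*+x'$ has at most $2^d\exp(-18\theta^2/d)$ possible values. For each
  value, at most $d+1$ starting stations $x'$ give a closing path through $z$. The
  contribution is at most $(d+1)^3\exp(-14\theta^2/d)\le q/2$.

  In all, the expectation is at most $5nq$ for a lane, and so at most $5nq\mu$ for a
  bundle.

  \smallskip
  \emph{Concentration.} For each $p$, take the union of the guides of $p$ and $p'$
  with whatever detour, closing path or substitute guides the pair has. These sets
  do not depend on the schedules, and they are independent as $p$ varies. By
  translation invariance for the guides, and by (b), (c) and (d), the expected
  number of them from one bundle that contain $z$ is at most $3n\mu$. By Chernoff's
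  bound, this number is at most $6n\mu$ except with probability $\exp(-n\mu)$. In
  each plan, at most $(T+1)\mu$ seats of the bundle ever visit $z$. Outside the
  exceptional event, then, at most $7n\mu$ footprints from the bundle contain $z$.

  Truncate the number of such footprints at $7n\mu$. This gives $\mu$ independent
  bounded variables, one for each bundle. By Hoeffding's bound, their sum is at most
  \[
    5nq\mu^2+7n\mu^{5/3}\le6nq\lambda,
  \]
  except with probability $\exp(-2\mu^{1/3})$. Since $\mu\ge\exp(n^{0.9})$, a union
  bound over all stations, all bundles and both plans shows that with positive
  probability no truncation occurs and both plans have the required congestion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
  By Corollary~\ref{cor:benes} we may assume that $n$ is large. By
  Proposition~\ref{prop:three} with $U=Z\times Z'$, every permutation of $Q_n$ is the
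  product of a sort, a permutation $\pi$ that preserves every lane, and another sort.
  The sorts cost at most $8s$ moves, so it remains to bound $\len(\pi)$.

  Take the two plans of Proposition~\ref{prop:plans} and put $C=\ceil{6nq\lambda}$.
  Since $n^{2B}=\exp(O((\log n)^{5/4}))$ and $q=\exp(-\sqrt n)$, we have $C\ge\mu$ and
  $2n^{2B}C\le\lambda/n^3$. Proposition~\ref{prop:execute} gives placements $F$ and
  $F'$ for the two plans, each of length at most $T+4Bs$.

  Compare the placements $F$ and $G=F'\pi$. For each token $p$, follow its remaining
  walk from the station of $F(p)$ to its target, and then follow the remaining walk of
  $\pi(p)$ backward to the station of $F'(\pi(p))$. A walk is omitted when its token
  is already at the target. The combined walks have length at most $14\theta$ and
  congestion at most $2n^{2B}C$. By Proposition~\ref{prop:sparse},
  $\len(GF^{-1})\le14\theta+O(s)$. Finally, $\pi=(F')^{-1}(GF^{-1})F$, and so
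  \[
    \len(\pi)\le2(T+4Bs)+14\theta+O(s)\le d+16\theta+O(n/B^2)=n+O(n/B).
  \]
  Since $B>\frac12(\log_2n)^{1/4}$, the theorem follows.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Concluding Remarks}\label{sec:conclusion}

Theorem~\ref{thm:main} settles the growth rate of $\rt(Q_n)$, but it does not give
the exact value, and it improves on the bound $2n-2$ only when $n$ is very large. We
know of no lower bound beyond the $n+1$ of~\cite{LLY}, so it is natural to ask whether
$\rt(Q_n)=n+O(1)$. We have not tried to optimize the exponent $1/4$. The logarithm
comes from Lemma~\ref{lem:approx}, where one move can select among only polynomially
many labels and makes no progress itself. A version of that lemma in which the
selecting moves also make progress would be a first step toward an error term of the
form $n^{1-\delta}$.

The same question can be asked for the Cartesian powers of any connected graph. For
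the cube, twice the mean distance happens to equal the diameter, and this is why a
random intermediate station costs nothing to first order. In general these two
quantities differ, and bottlenecks in the graph supply further lower bounds. It would
be interesting to know which of these effects determines the leading constant.

\end{document}
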